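\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\dd}{\mathfrak d}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Anomalous Dissipation in Smoothly Forced 2d Boussinesq]
{Anomalous Scalar Dissipation in Smoothly Forced Solutions\\ of the 2d Boussinesq Equations with Vertical Viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A turbulent fluid is expected to dissipate the variance of a scalar that it carries at a rate which does not vanish with the diffusivity. We show that this can happen in a fluid that starts at rest and is driven by forces that are $C^\infty$ in space and time. The fluid obeys the 2d Boussinesq equations on the torus, with vertical viscosity and no thermal diffusion. The solution is smooth before a prescribed time $T$. As $t\nearrow T$, its vorticity becomes unbounded above and below in every open subset of a strip of nearly full measure. By that time every $C^1$ passive scalar has lost its variance, up to a prescribed small error, for all sufficiently small diffusivities. The forces depend neither on the scalar nor on its diffusivity.
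\end{abstract}

\maketitle

\section{Introduction}

This article concerns the initial value problem
\begin{equation}\label{B}
\begin{cases}
u_t+(u\cdot\nabla)u=-\nabla p+\nu u_{yy}+\theta e_2+f,\\
\nabla\cdot u=0,\\
\theta_t+u\cdot\nabla\theta=g,\\
u(0,\cdot)=0,\quad\theta(0,\cdot)=0,
\end{cases}
\qquad (x,y)\in\T^2=(\mathbb R/2\pi\mathbb Z)^2,
\end{equation}
together with a passive scalar of diffusivity $\kappa\ge0$,
\begin{equation}\label{tracer}
\phi^\kappa_t+u\cdot\nabla\phi^\kappa=\kappa\Delta\phi^\kappa,\qquad\phi^\kappa(0,\cdot)=\phi_0 .
\end{equation}
For $\kappa>0$ and bounded $u$,
\begin{equation}\label{balance}
\|\phi_0\|_{L^2}^2-\|\phi^\kappa(T)\|_{L^2}^2=2\kappa\int_0^T\|\nabla\phi^\kappa\|_{L^2}^2\,dt .
\end{equation}
The dissipation is called \emph{anomalous} if \eqref{balance} does not tend to zero with $\kappa$. When $f$ and $g$ are smooth, this requires a singularity of \eqref{B}, and one that affects a positive fraction of the fluid.

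Sarria and Wu \cite{SW} proved blowup for inviscid Boussinesq flows of stagnation-point form. These flows are at most linear in $y$, so vertical viscosity does not act on them, but they have infinite energy. They also suggested that some of them might blow up everywhere, toward both directions of infinity. Unforced solutions of finite energy remain smooth under full viscosity (\cite{Chae} \cite{HL}), under horizontal viscosity (\cite{DP}), and under vertical viscosity combined with vertical thermal diffusion (\cite{CW}). See \cite{ACS} for other partially dissipative cases. None of these theorems covers vertical viscosity alone.

Smooth inviscid solutions of finite energy are now known to blow up. Chen and Hou \cite{CH} proved this in the presence of a boundary. Following the cascade method of C\'ordoba and Mart\'inez-Zoroa \cite{CM}, Alp\"oge and Buckmaster \cite{AB} obtained interior blowup with smooth forcing. After the Euler construction \cite{OAI}, the force was removed by Chen, Hou and Xiang \cite{CHX} and by Shao, Wei and Zhang (see \cite{SWZ}). To our knowledge, none of these singularities is known to cause anomalous dissipation.

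The examples of anomalous dissipation that we know are of a different kind. The velocity is prescribed (\cite{DEIJ} \cite{CCS} \cite{EL} \cite{AV}), or is a rough weak solution of the Euler equations (\cite{BSW}), or is driven by forces that are not uniformly smooth (\cite{BD}). In our results the data and the forces are smooth, and the fluid produces the roughness.

\begin{theorem}\label{main}
Let $\nu,T,\varepsilon>0$ and $0<\lambda<1$. There exist $f,g\in C^\infty([0,T]\times\T^2)$ and $\kappa_0>0$ with the following properties. The problem \eqref{B} has a smooth solution on $[0,T)$, with $u,\theta\in L^\infty(0,T;C^\lambda)$. For every mean-zero $\phi_0\in C^1(\T^2)$ and every $0<\kappa<\kappa_0$,
\[
2\kappa\int_0^T\|\nabla\phi^\kappa\|_{L^2}^2\,dt\ \ge\ \|\phi_0\|_{L^2}^2-\varepsilon\|\phi_0\|_{C^1}^2 .
\]
\end{theorem}

\begin{theorem}\label{second}
The solution in Theorem \ref{main} can be chosen so that the following also hold.
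\begin{enumerate}
\item[(i)] There is a horizontal strip $\Sigma$ with $|\T^2\setminus\Sigma|<\varepsilon$ such that, for every nonempty open set $O\subset\Sigma$,
\[
\limsup_{t\nearrow T}\,\sup_O\nabla\times u=+\infty,\qquad \liminf_{t\nearrow T}\,\inf_O\nabla\times u=-\infty .
\]
\item[(ii)] For $\kappa=0$ and $\phi_0$ as above, $\|\phi^0(t)\|_{L^2}$ is constant on $[0,T)$, whereas the weak limit at time $T$ satisfies $\|\phi^0(T)\|^2_{L^2}\le\varepsilon\|\phi_0\|^2_{C^1}$.
\end{enumerate}
\end{theorem}

\begin{remark}
A magnetic field $\phi^\kappa e_3$ normal to the plane obeys \eqref{tracer}, and its Lorentz force is a gradient. Theorem \ref{main} therefore also gives anomalous Ohmic dissipation of magnetic energy, with smooth data and forces that are independent of the resistivity.
\end{remark}

The mechanism is as follows. A thin horizontal layer carrying a temperature wave $\cos Mx$ drives a vertical velocity of the same frequency. Vertical viscosity does not damp the oscillation in $x$. It carries it across the torus, and we call the result a \emph{beam}. A very weak horizontal shear blocks the beam, so a smooth force can turn it on and off. The beam first imprints a wave on the next layer. This wave is tilted and then folded by a second beam, and another tilt makes one of its high harmonics vertical. The new layer now emits at a higher frequency and with a larger vorticity. Meanwhile the beams, alternating with weak shears, mix the rest of the fluid.

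The frequency multiplication is an echo effect. It is analogous to Stupakov's harmonic generation in electron beams \cite{Stu}; for echoes in the Boussinesq equations see \cite{Zil}. Absorbing errors of infinite order into the force is an idea from \cite{CM} and \cite{AB}. The mixing argument iterates expanding curves, as is usual for standard maps with large coefficient (see \cite{Blu}).

In \S\ref{linear} we set up the geometry and prove the linear estimates. The solution is constructed in \S\ref{cascade}, and the two theorems are proved in \S\ref{mixing}. Some final remarks are in \S\ref{end}.

\section{Shears, Beams and Oscillatory Profiles}\label{linear}

After rescaling $t$, $u$ and $\theta$, we may take $\nu=1$. We look for
\[
u=(U(t,y)-\psi_y,\ \psi_x),\qquad\theta=\bar\theta(t,y)+\vt .
\]
Write $\langle\cdot\rangle$ for the mean in $x$, and let $\partial_x^{-1}$ annihilate that mean. Put $\{a,b\}=a_xb_y-a_yb_x$ and $\cL=\partial_t+U\partial_x-\partial_y^2$, and define
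\begin{equation}\label{res}
\begin{gathered}
R_1=\cL\psi-\partial_x^{-1}\vt+\cN(\psi),\qquad R_2=\vt_t+U\vt_x+\bar\theta_y\psi_x+\{\psi,\vt\},\\
\cN(\psi)=\langle\psi_x\psi_y\rangle+\partial_x^{-2}\big(\{\psi,\Delta\psi\}+\cL\psi_{yy}-U_{yy}\psi_x\big).
\end{gathered}
\end{equation}
The vorticity equation and the horizontal mean of the momentum equation show that the equations in \eqref{B} hold with
\begin{equation}\label{force}
f=(U_t-U_{yy}-\langle R_1\rangle_y)e_1+\nabla^\perp\Delta^{-1}\partial_x^2R_1-\frac{e_2}{4\pi^2}\int_{\T^2}\theta,\qquad g=\bar\theta_t+R_2,
\end{equation}
where $\nabla^\perp=(-\partial_y,\partial_x)$. Since $\frac d{dt}\int\theta=\int g$, the forces are smooth up to time $T$ as soon as $U,\bar\theta,R_1,R_2$ are.

\subsection*{Scales and shears}
Fix $\max(\lambda,3/4)<\gamma<1$ and put $c=\min(\gamma/4,2-2\gamma)$. Take $\eta>0$ small, and then $n_0$ large. We use the following sequences, usually omitting the index $n$:
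\[
\tau=n^{-6},\quad\rho=n^{-2},\quad r=n^{-20},\quad b=e^n,\quad m=\lceil e^{n^8}\rceil,\quad q=e^{n^{17/2}},\quad M=m_1\cdots m_{n-1},\quad\beta=M^{-(1-\gamma)/2}.
\]
Then $\log M\sim n^9/9$ and, as $n\to\infty$,
\begin{equation}\label{hier}
e^{Cn^6}=m^{o(1)},\qquad m=q^{o(1)},\qquad q=M^{o(1)},\qquad M_{n+1}=mM=M^{1+o(1)}.
\end{equation}
A quantity is \emph{negligible} if it is $O(M^{-N})$ for every $N$.

Represent $y$ in $[-\eta,2\pi-\eta)$, and set
\[
t_n=T-10\sum_{j\ge n}\tau_j,\qquad y_n=-10\sum_{j\ge n}\rho_j,\qquad L_n=\{|y-y_n|\le r_n\}.
\]
The $n$th \emph{cycle} is $[t_n,t_{n+1}]$, for $n\ge n_0$. It consists of ten \emph{slots} of length $\tau$. Its source is the layer $L_n$ and its target is $L_{n+1}$. It has two \emph{windows}:
\[
(\text{slot }3)\times[y_n-\rho,\ y_{n+1}+\rho],\qquad(\text{slot }7)\times[y_n-\rho,\ 2\pi-2\eta].
\]
All cutoffs below are rescalings of fixed smooth functions. The shear $U$ is the sum of four kinds of terms.

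(a) \emph{The background.} In slots 1--9 its slope is $b/M$ on $y\ge y_n-4\rho$, multiplied by a cutoff that vanishes on the windows and equals one at distance $r$ from them. In slot 10 the slope is lowered to $b_{n+1}/M_{n+1}$, uniformly on $y\ge y_n+6\rho$. On $|y-y_n|\le4\rho$ it keeps the value $b/M$ until time $T$. We integrate this slope in $y$ and cut off the result outside $[-\eta/2,2\pi-3\eta/2]$.

(b) \emph{The tilt of the target.} It equals $M^{-1}\alpha'(t)(y-y_{n+1})$ for $|y-y_{n+1}|\le3\rho$ and vanishes for $|y-y_{n+1}|\ge4\rho$. The function $\alpha$ increases from $0$ to $k$ in slot 5 and from $k$ to $\alpha_*=k(m+1)/m$ in slot 9, and is constant otherwise. The number $k=M^{\gamma+o(1)}$ will be chosen later. With the usual exponentially flat step functions,
\begin{equation}\label{speed}
\alpha'\ge\operatorname{dist}(\alpha,\{0,k,\alpha_*\}).
\end{equation}

(c) \emph{The mixing shear.} It acts in slot 5 and is supported in $\eta/2<y<2\pi-2\eta$. On $\eta\le y\le2\pi-3\eta$ its slope is independent of $y$ and has time integral $\beta$.

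(d) \emph{Phase shears,} to be chosen later. They act within $2r$ of $y_n$ in slots 1 and 5, and within $2r$ of $y_{n+1}$ in slot 10. Each of their derivatives is at most $M^{-1+o(1)}$.

The changes made in cycle $n$ have $C^N$ norm at most $M^{-(1-\gamma)/2+o(1)}$ for each $N$. Hence $U$ is smooth up to time $T$.

\subsection*{Beams}
Let $G_t$ be the heat kernel on $\mathbb R$. On the mode $e^{ijMx}$, the Feynman--Kac formula gives the kernel of $\cL$ as
\begin{equation}\label{FK}
K(t,y;t',y')=G_{t-t'}(y-y')\ \mathbb E\exp\Big(-ijM\int_{t'}^tU(\sigma,B_\sigma)\,d\sigma\Big),
\end{equation}
where $B$ is the corresponding Brownian bridge from $y'$ to $y$. If $U_y$ is independent of $y$ and $MU_y\ge b$, the exponent is Gaussian, and computing its variance gives
\begin{equation}\label{couette}
|K|\le G_{t-t'}(y-y')\,e^{-j^2b^2(t-t')^3/12}.
\end{equation}
Only the background is present in slots 2--4 and 6--8. There we extend it linearly to $y\in\mathbb R$ and use a frame in which $U=0$ in the window. Differentiating \eqref{FK} gives
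\begin{equation}\label{Kder}
|\partial_y^a\partial_{y'}^{a'}K|\le m^{o(1)}|j|^{a+a'}\qquad\text{for }|y-y'|\ge\rho/2,\ j\ne0.
\end{equation}

\begin{lemma}\label{beam}
Suppose a window opens at time $t_0$. Let $\Theta$ be supported in $L_n$, and let $V$ solve
\[
V_t+iMUV-V_{yy}=\Theta(y)\,e^{-iM\int_{t_0}^tU}
\]
from the middle of the preceding slot, where $V=0$, to the middle of the following one. Suppose that $y\ge y_n+\rho$ and that $y$ is at least $\rho/2$ below the top of the window. Then, uniformly,
\begin{align*}
V(t,y)&=\Big(\int\Theta+o(\|\Theta\|_{L^1})\Big)\int_0^{t-t_0}G_\sigma(y-y_n)\,d\sigma,\qquad \tfrac\tau2\le t-t_0\le\tau,\\
D(y):=\int Ve^{iM\int_{t_0}^tU}\,dt&=\Big(\int\Theta+o(\|\Theta\|_{L^1})\Big)\int_0^\tau(\tau-\sigma)G_\sigma(y-y_n)\,d\sigma .
\end{align*}
Both integrals in $\sigma$ are at least $e^{-Cn^6}$.
\end{lemma}

\begin{proof}
The lower bound follows from $\tau=n^{-6}$. Insert \eqref{FK} in Duhamel's formula. By \eqref{couette}, and because $e^{-\rho^2/(16r)}$ is negligible, only times $t',t\in[t_0-2r,t_0+\tau+2r]$ contribute more than a negligible amount. We have $|K|\le G_{t-t'}$, and lengthening the time interval by $4r$ changes the Gaussian integrals by a factor $1+O(r/\tau^2)$. So we may restrict both times to the window. The part with $t-t'<\tau/4$ is relatively $o(1)$, since $\rho^2/\tau=n^2$. In the remaining part, the bridge stays in the window with probability $1-o(1)$, and $|y'-y_n|\le r\ll\tau$. Thus $K=(1+o(1))G_{t-t'}(y-y_n)$ there.
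\end{proof}

\subsection*{Profiles}
The functions $\psi$ and $\vt$ will be supported in zones of two kinds.

The \emph{layer zone} of $L_{n+1}$ is $\{t_n\le t\le T,\ |y-y_{n+1}|\le3\rho_{n+1}\}$. There our functions have the form
\[
F(t,y,X,Y),\qquad X=Mx-\alpha(t)y,\quad Y=ky,
\]
with a smooth profile $F$ that is $2\pi$-periodic in $X$ and $Y$. On profiles, $\partial_x$ acts as $M\partial_X$, the physical derivative $\partial_y$ acts as
\[
\dd=\partial_y-\alpha\partial_X+k\partial_Y,
\]
and $\partial_t+U\partial_x$ acts as $\partial_t+A\partial_X$ with $A=MU-\alpha'y$. Each $\partial_y^aA$ with $a\ge1$ is at most $M^{o(1)}$.

The \emph{gap} of cycle $n$ consists of the points in slots 2--4 and 6--8 with $y\ge y_n+2\rho_n$ and $|y-y_{n+1}|\ge2\rho_{n+1}$. There our functions have the form $F(t,y,Mx)$.

We write $F=O_s$ if, in the zones of index $n$ and for all $N$ and $a$, the profiles satisfy
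\[
\sup_t\|F\|_{H^N}\le M^{-s+o(1)},\qquad\sup_t\|\partial_t^aF\|_{H^N}\le M^{C+3a+o(1)},
\]
with $C$ independent of $N$ and $a$. We add ``in $L^p_t$'' if the first supremum is replaced by an $L^p$ norm. In either case, interpolation bounds the physical space-time $C^N$ norm by $M^{-s+3N+3+o(1)}$. The bound on time derivatives is preserved by products and by solving the evolution equations below, since $\dd^2$ and $A\partial_X$ cost at most $M^2$. We will not check it again. Note that $\partial_x^{\pm1}$ maps $O_s$ to $O_{s\mp1}$, and $\dd$ maps $O_s$ to $O_{s-\gamma}$.

Suppose $|\alpha-\alpha_0|\le2k^{1/2}$ for some $\alpha_0\in\{0,k,\alpha_*\}$. Put $\dd_0=k\partial_Y-\alpha_0\partial_X$, and let $\Pi$ be the projection onto its kernel, the \emph{resonant} modes. On all other modes $|\dd_0|\ge k/m$. When $\alpha=0$ or $k$, the resonant modes are the $e^{ijMx}$. When $\alpha=\alpha_*$ they are the $e^{ijM_{n+1}x}$, because then
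\begin{equation}\label{newphase}
mX+(m+1)Y=M_{n+1}x .
\end{equation}
In a gap we set $\Pi=I$. Thus, around a window, the source, the gap and the target have the same resonant modes. In the first layer $L_{n_0}$ we use only the modes $e^{ijM_{n_0}x}$, and $\Pi=I$.

Let $\mathcal S$ be the union of the windows and the sets $[t_{n-1},T]\times L_n$. A function is \emph{confined} if the following hold for some $C$ independent of $n$. Its nonconstant Fourier modes in $(X,Y)$ are negligible at distance more than $Cr$ from $\mathcal S$. Moreover, while $\alpha$ is at rest, its nonresonant modes are negligible at distance more than $Cr$ from the layer.

We say that $\psi$ has \emph{order $s$} if it is confined and
\begin{equation}\label{order}
\psi,\ \cL\psi=O_{s+1},\qquad\dd\psi=O_{s+1}\ \text{in }L^2_t,\qquad\dd\psi=O_{s+1-\gamma/2}.
\end{equation}
We say that $\vt$ has \emph{order $s$} if $\vt=O_s$ and $\vt$ is supported in the layers. Finally, a function of $(t,y)$ is \emph{slow of order $s$} if each of its derivatives is at most $M^{-s+o(1)}$.

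\begin{lemma}\label{solve}
Let $F=O_{s+1}$ be confined, and suppose its constant mode is also negligible at distance more than $Cr$ from $\mathcal S$. Then there are $\psi$ of order $s$ and a slow function $h$ of order $s+1$ such that $\cL\psi-F-h$ is negligible.
\end{lemma}

\begin{proof}
Split the constant mode into pieces, each supported within $O(r)$ of one layer or one window. For each piece, solve the heat equation on $\mathbb R$ and multiply by a cutoff that equals one within distance $r$ of its support. The cutoff error is slow by interior regularity for the heat equation. The sum of these errors is $h$.

The other modes are solved forward in time, layer by layer, on $y\in\mathbb R$ with $U$ extended linearly. There is one exception. Around a window we solve for the resonant modes of the source, the gap and the target together, starting from zero in the middle of the preceding slot. By \eqref{couette}, after a time $\tau/4$ this solution differs negligibly from the sum of the two layer solutions, and we pass from one to the other with a cutoff in time. In the slot after the window we separate the layers in the same way, using the confinement proved below. In particular, each zone depends on a bounded number of zones.

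The derivatives $\partial_y,\partial_X,\partial_Y$ commute with $\dd$, and $[\partial_y^a,A\partial_X]$ contains fewer than $a$ derivatives in $y$. The energy estimate and induction on $a$ therefore give $\psi=O_{s+1}$, and $\dd\psi=O_{s+1}$ in $L^2_t$. Next, $\cL\dd\psi=\dd F-MU_y\psi_X$ and $|MU_y|\le M^{\gamma+o(1)}$. Hence, in addition to the initial value,
\[
\sup_t\|\dd\psi\|_{L^2}^2\quad\text{is bounded by}\quad C\|F\|_{L^2_tL^2}^2+M^{\gamma+o(1)}\|\psi_X\|_{L^2_tL^2}\|\dd\psi\|_{L^2_tL^2}.
\]
The same induction handles derivatives, and \eqref{order} follows.

It remains to prove confinement. Consider first the nonresonant modes while $\alpha$ is at rest, and the modes $e^{ilY}$, $l\ne0$, at all times. Let $I\Subset I'$ be intervals whose endpoints are separated by a fixed multiple of $r$, and suppose the source and the initial value are negligible on $I'$. The local energy inequality and $\dd_0=\dd-\partial_y$ give, for these modes and up to a negligible error,
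\[
\|\psi\|_{L^2_tH^N(I)}\le k^{-1}M^{o(1)}\|\psi\|_{L^2_tH^{N+1}(I')}.
\]
Iteration and interpolation show that these modes are negligible on $I$.

Every other nonconstant mode has a horizontal wavenumber $\xi\neq0$. Away from $\mathcal S$, the slope $U_y$ is locally independent of $y$ and $|\xi|U_y\ge b$. Cut off the mode to a backward cylinder of size $r$ in which the source is negligible, and apply \eqref{couette}. The cutoff errors are at distance at least $r/2$, in $t$ or in $y$, from the point considered. Their contribution is negligible, because both $\exp(-b^2r^3/96)$ and $\sup_{\sigma>0}\exp(-r^2/(32\sigma)-b^2\sigma^3/12)$ are. Finally, cut off $\psi$ outside a neighborhood of $\mathcal S$, and its nonresonant part outside a neighborhood of the layers.
\end{proof}

Only one nonlinear term is not perturbative. Let $\chi$ equal one on $[-1,1]$ and vanish outside $[-2,2]$, and put
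\[
Q(\psi,\vt)=\sum_{\alpha_0\in\{0,k,\alpha_*\}}\chi\big(k^{-1/2}(\alpha-\alpha_0)\big)\,(\Pi\psi)_x\,\dd_0\vt .
\]
At most one summand is nonzero at a time. Since $\dd_0\Pi=0$, we have $\Pi Q=0$.

\begin{lemma}\label{nonlin}
If $\psi$ has order $s$ and $\vt$ has order $s'$, then $Q(\psi,\vt)=O_{s+s'-\gamma}$ and
\[
(I-\Pi)\psi_x=O_{s+c}\ \text{ where $\Pi$ is defined},\qquad\{\psi,\vt\}-Q(\psi,\vt)=O_{s+s'-\gamma+c}\ \text{ in }L^1_t .
\]
If also $s\ge\gamma$ and $\tilde\psi$ has order $\gamma$, then $\cN(\tilde\psi+\psi)-\cN(\tilde\psi)=O_{s+1+c}$, and this difference satisfies the confinement hypotheses of Lemma \ref{solve}.
\end{lemma}

\begin{proof}
The bound on $Q$ is immediate. By \eqref{order}, the term $\psi_y\vt_x$ gains a factor $M^{-\gamma/2}$ over this bound. When $|\alpha-\alpha_0|\le2k^{1/2}$, the operator $\dd-\dd_0$ costs only $M^{\gamma/2+o(1)}$. Hence $\dd_0\psi=O_{s+1-\gamma/2}$ and $(I-\Pi)\psi=O_{s+1+\gamma/2}$. So at these times $\psi_x\dd\vt-(\Pi\psi)_x\dd_0\vt$ also gains $M^{-\gamma/2}$.

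At the times when $\alpha$ is at least $k^{1/2}$ away from all three values, \eqref{speed} gives $\alpha'\ge k^{1/2}$. For a mode $e^{i(lX+l'Y)}$ with $l\ne0$, those among these times at which $|l'k-l\alpha|\le k^{1/4}$ have measure $O(k^{-1/4})$. At the others we use that $(\dd-\partial_y)\psi=O_{s+1}$ in $L^2_t$. Summing over the modes gives $\psi_x=O_{s+\gamma/4}$ in $L^1_t$ on this set of times, as required.

In $\cN$, each quadratic term contains a factor $\dd\psi$ or $\dd\tilde\psi$, and $\Delta$ costs $M^{2+o(1)}$. These terms gain $M^{-\gamma/2}$. The linear terms gain $(k/M)^2$, since $\cL\psi_{yy}=(\cL\psi)_{yy}-2U_y\psi_{xy}-U_{yy}\psi_x$. For confinement, note that every term contains a nonconstant mode, and that products of resonant modes are resonant.
\end{proof}

\section{Construction of the Cascade}\label{cascade}

Lemma \ref{nonlin} leads to the reduced system
\begin{equation}\label{red}
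\cL\psi=\partial_x^{-1}\vt,\qquad\vt_t+U\vt_x+\bar\theta_y(\Pi\psi)_x+Q(\psi,\vt)=0 .
\end{equation}
We will take $\bar\theta$ smooth and supported in the targets during slot 3.

This system is triangular. When $\alpha$ is near $\alpha_0$, the pair $(\Pi\psi,\Pi\vt)$ solves a closed linear system. The proof of Lemma \ref{solve} applies to it, with Gronwall's inequality for $(\Pi\psi_x,\Pi\vt)$, since $\bar\theta_y$ is bounded. Next, $\vt$ solves a transport equation in the two angles, with $y$ as a parameter. In integer coordinates adapted to $\ker\dd_0$, the speed of the resonant angle depends only on $(t,y)$. The speed of the other angle depends only on $(t,y)$ and the resonant angle. If $\Pi\psi$ has order $\gamma$, two integrations therefore show that every spatial derivative of the flow, and of its inverse, is at most $M^{o(1)}$. So this transport preserves $O_s$, and accepts sources that are $O_s$ in $L^1_t$. Last, Lemma \ref{solve} gives $(I-\Pi)\psi$. When $\alpha$ is not near any $\alpha_0$, we solve first for $\vt$ and then for $\psi$. The same order of solution applies to the linearization of \eqref{red}.

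Each cycle loses only a factor $M^{o(1)}$ in these estimates, but the losses must not accumulate. We prevent this with a rapidly varying phase shear that acts as a filter. For $z\in\mathbb C$ with $|z|\le1/2$, define $\Phi(z,\sigma)\in\mathbb R$ by Kepler's equation
\[
\Phi+\im(\bar ze^{i\Phi})=\sigma .
\]
Since $d\sigma=(1+\re(\bar ze^{i\Phi}))\,d\Phi$, we have
\begin{equation}\label{mask}
\frac1{2\pi}\int_0^{2\pi}e^{ij\Phi(z,\sigma)}\,d\sigma=\begin{cases}z/2,&j=1,\\0,&j\ge2.\end{cases}
\end{equation}
For a function $a(y)$ supported in a layer, let $[a]_j$ be the infimum of $j\|P\|_{L^\infty}+\|\tilde P\|_{L^\infty}$ over all decompositions $a=P_y+\tilde P$ with $P,\tilde P$ supported in that layer.

\begin{lemma}\label{filter}
Suppose $|z(y)|\le1/2$ and $|z'|\le m^C$. Then, uniformly in $j\ge1$,
\[
\Big[ae^{ij\Phi(z,qy)}-\mathbf 1_{j=1}\tfrac{az}2\Big]_j\le\frac{m^{C'}}q\big(\|a\|_{L^\infty}+j^{-1}\|a'\|_{L^\infty}\big).
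\]
Also, if $d_z$ denotes the real differential in $z$, then $\big[a\,d_ze^{i\Phi}(z,qy)[z_1]-az_1/2\big]_1\le m^{C'}q^{-1}\|a\|_{C^1}\|z_1\|_{C^1}$.
\end{lemma}

\begin{proof}
Let $I_j(z,\sigma)=\int_0^\sigma(e^{ij\Phi}-\mathbf 1_{j=1}z/2)\,d\sigma'$. It is periodic in $\sigma$ by \eqref{mask}. Changing the variable of integration to $\Phi$ shows that $|I_j|\le C/j$ and $|d_zI_j|\le C$. Take $P=q^{-1}aI_j(z,qy)$. For the second claim take $P=q^{-1}a\,d_zI_1(z,qy)[z_1]$.
\end{proof}

\begin{proposition}\label{lead}
The numbers $k$, the phase shears, and a function $\bar\theta$ that is smooth up to time $T$ can be chosen so that \eqref{red} has, up to negligible errors, a solution $(\psi_0,\vt_0)$ of order $\gamma$. In both windows of cycle $n$, the resonant temperature in $L_n$ is a horizontal translate of $\re(\Theta_n(y)e^{iMx})$, where, for an absolute constant $C$,
\begin{equation}\label{ind}
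C^{-1}M^{-\gamma}\le\Big|\int\Theta_n\Big|\le\|\Theta_n\|_{L^1}\le CM^{-\gamma}.
\end{equation}
\end{proposition}

\begin{proof}
For $n=n_0$ take a nonnegative bump $\Theta_{n_0}$ of mass $M^{-\gamma}$. Assume \eqref{ind} in cycle $n$. We construct the next source.

\emph{Imprint.} Let $\chi_3(t)$ be a nonnegative bump of height one in the second half of slot 3, and put
\[
\bar\theta=\mu\,\chi_3(t)\,r\,\chi\big(4(y-y_{n+1})/r\big).
\]
Write the resonant vertical velocity as $\re(Ve^{iMx})$, and let $D_1=\int\chi_3V\,dt$. At the end of slot 3 the target carries the wave $\re(a(y)e^{iX})$, where
\[
a=-4\mu\,\chi'\big(4(y-y_{n+1})/r\big)D_1(y).
\]
Let $d$ be the value of $|D_1(y_{n+1})|$ when $\mu=0$. Lemma \ref{beam} gives $d=M^{-\gamma}m^{o(1)}$. Choose
\[
\mu=M_{n+1}^{-\gamma}m^{1/2}/(rd)=m^{1/2-\gamma+o(1)}.
\]
Since $\gamma>1/2$, the $C^N$ norms of the functions $\bar\theta$ are summable in $n$. The imprinted wave changes $V$ by $O(\mu M^{-\gamma})=o(d)$. Hence $|D_1|=(1+o(1))d$ near the target. By \eqref{Kder} and Gronwall's inequality, each derivative of $D_1/d$ is at most $m^{o(1)}$ there.

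\emph{Folding.} After slot 5 we have $\alpha=k$. The wave $e^{iX}$ is now nonresonant, and the resonant angle is $Z=X+Y=Mx$. The target therefore does not affect the second beam. Let $D$ be the displacement of this beam, as in Lemma \ref{beam}. It is independent of $k$, has size $M^{-\gamma}m^{o(1)}$, and is constant near the target up to a factor $1+o(1)$.

We have $\dd_0Z=0$ and $\dd_0X=-k$. In angles that follow the background shear, the second equation of \eqref{red} turns the wave into
\begin{equation}\label{fold}
\re\Big(a\,e^{iX}e^{ik\re(De^{iZ})}\Big)=\re\sum_{l\in\mathbb Z}a\,i^lJ_l(k|D|)\,e^{il\arg D}e^{i(X+lZ)},
\end{equation}
where $J_l$ is the Bessel function. By \eqref{newphase}, only the term $l=-m-1$ and its conjugate are resonant for $\alpha_*$. Since $\Pi Q=0$, the resonant temperature at the end of slot 9 is $\re(He^{iM_{n+1}x})$, with
\begin{equation}\label{H}
|H|=|a|\,|J_{m+1}(k|D|)|,\qquad H=(\text{real function})\cdot e^{i\varphi(y)}.
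\end{equation}
Here $\varphi$ is real, and every derivative of $\varphi$ and of $M_{n+1}^\gamma H$ is bounded by a power of $m$.

We use Debye's expansion (\cite[Ch.~8]{Wat}). Uniformly for $\xi$ in compact subsets of $(1,\infty)$,
\[
J_l(l\xi)=\Big(\frac2{\pi l\sqrt{\xi^2-1}}\Big)^{1/2}\cos\Big(l\big(\sqrt{\xi^2-1}-\operatorname{arcsec}\xi\big)-\frac\pi4\Big)+O(l^{-3/2}).
\]
Let $k|D(y_{n+1})|/(m+1)$ range over $[2,3]$. For each $y$ in the target, $J_{m+1}(k|D|)^2\le C/m$, and its average over $k$ is at least $1/(Cm)$. By Fubini's theorem, some $k$ in this range gives
\begin{equation}\label{Hb}
\|H\|_{L^\infty}\le CM_{n+1}^{-\gamma}/r,\qquad\int|H|^2\ge M_{n+1}^{-2\gamma}/(Cr).
\end{equation}
These constants are absolute, and $k=M^{\gamma+o(1)}$ as promised.

\emph{Filtering.} Put $z=\bar H/(2\|H\|_{L^\infty})$. In slot 10, apply a phase shear whose displacement on the target is $-\Phi(z(y),qy)/M_{n+1}$. It multiplies the coefficient of $e^{ijM_{n+1}x}$ by $e^{ij\Phi}$. The background adds only a phase that is linear in $y$ on the layer. We use the phase shears in slots 1 and 5 of the next cycle to cancel that phase at the opening of each window. Then
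\[
\Theta_{n+1}=He^{i\Phi(z,qy)},\qquad\int\Theta_{n+1}=\frac{\int|H|^2}{4\|H\|_{L^\infty}}+O(m^Cq^{-1}M_{n+1}^{-\gamma})
\]
by Lemma \ref{filter}. With \eqref{hier} and \eqref{Hb}, this proves \eqref{ind} for $n+1$.

By \eqref{Kder}, all bounds in the new layer depend on the old source only through \eqref{ind}. The triangular structure now shows that $(\psi_0,\vt_0)$ has order $\gamma$ in every zone.
\end{proof}

We next solve the linearized system, using the filter as an additional unknown.

\begin{proposition}\label{lin}
Let $s>\gamma$. Suppose that $F_1=O_{s+1}$ is as in Lemma \ref{solve}, and that $F_2=O_s$ in $L^1_t$ is supported in the layers. There exist $(\psi_1,\vt_1)$ of order $s$, a slow function $h$ of order $s+1$, and a slow shear $U_1$ of order $s+1-\gamma$ supported in the layers, such that up to negligible errors
\begin{gather*}
\cL\psi_1-\partial_x^{-1}\vt_1+U_1\partial_x\psi_0=F_1+h,\\
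(\partial_t+U\partial_x)\vt_1+\bar\theta_y(\Pi\psi_1)_x+Q(\psi_0,\vt_1)+Q(\psi_1,\vt_0)+U_1\partial_x\vt_0=F_2 .
\end{gather*}
\end{proposition}

\begin{proof}
Solve cycle by cycle, with zero initial data and in the triangular order. At the end of slot 9, write the nonconstant resonant part of $\vt_1$ in the target as $\re\sum_{j\ge1}H_je^{ijM_{n+1}x}$. With $\varphi$ from \eqref{H}, set
\[
z_1=-\frac{e^{-2i\varphi}H_1}{2\|H\|_{L^\infty}}.
\]
Since $\bar H=He^{-2i\varphi}$, we have
\begin{equation}\label{cancel}
H_1z+Hz_1=0 .
\end{equation}
Let $U_1$ be the first variation of the filtering shear when $z$ varies in the direction $z_1$. Apart from the background phase and the contribution of $F_2$, the amplitudes after slot 10 are
\[
a_j^{(n+1)}=H_je^{ij\Phi}+\mathbf 1_{j=1}H\,d_ze^{i\Phi}[z_1].
\]
Put $e_j^{(n)}=[a_j^{(n)}]_j$ and $\mathcal E_n(N)=\sum_{j\ge1}j^Ne_j^{(n)}$. We claim that, for each sufficiently large $N$,
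\begin{equation}\label{rec}
\mathcal E_{n+1}(N)\le q^{-1/2}\mathcal E_n(N)+M^{-s+o(1)}.
\end{equation}

The resonant stream function is restarted before each window. So the target depends only on the $a^{(n)}_j$ and on $F_1,F_2$ in a bounded number of zones. The latter contribute the last term of \eqref{rec}. By linearity we may now set them to zero.

By \eqref{Kder} and one integration by parts, the $j$th harmonic of either beam near the target is at most $m^{o(1)}e_j^{(n)}$, and each $y$-derivative costs at most $jm^{o(1)}$. The same holds for the imprint. Folding multiplies the imprinted harmonic $e^{ijX}$ by $e^{ijk\re(De^{iZ})}$. This factor has modulus one, and its $y$-derivative is at most $jm^C$. The product and its conjugate contribute only to $H_j$, because multiplication by a function of $Z$ preserves $l-l'$ in $e^{i(lX+l'Y)}$. For the same reason, the variation of the second beam, acting on \eqref{fold}, contributes only to $H_1$. Therefore
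\[
\|H_j\|_{L^\infty}+j^{-1}\|H_j'\|_{L^\infty}\le m^Ce_j^{(n)}\quad(j\ge2),\qquad\|H_1\|_{C^1}\le m^C\sum_{j\ge1}j^Ce_j^{(n)},
\]
with an absolute constant $C$. By Lemma \ref{filter} and \eqref{cancel}, filtering gains a factor $m^{C'}/q$ in every harmonic, including the first. This proves \eqref{rec}.

Since $q^{-1/2}\le\frac12m^{-s}$ for large $n$, the recursion gives $\mathcal E_n(N)\le M^{-s+o(1)}$ for each $N$. By \eqref{Kder}, the beams arriving at each target are then $O_s$. The triangular estimates give the asserted orders in that layer and in the following gap, and also the order of $U_1$.
\end{proof}

\begin{proposition}\label{exact}
There are forces $f,g\in C^\infty([0,T]\times\T^2)$ for which \eqref{B} has a smooth solution on $[0,T)$, vanishing for $t\le T/2$ and bounded in $C^\lambda$. In the strip $\Sigma'=\{\eta\le y\le2\pi-3\eta\}$, the velocity is a horizontal shear before $t_{n_0}$. During cycle $n$ it is the sum there of the background, the mixing shear and $\nabla^\perp\psi$. In $\Sigma'$, the function $\psi$ is supported in slots 6--8, has a profile depending on $(t,y,Mx)$, and satisfies
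\begin{equation}\label{close}
\psi=\psi_0+O_{\gamma+1+c/2}.
\end{equation}
\end{proposition}

\begin{proof}
Start from $(\psi_0,\vt_0,U)$ and $h=0$. By Lemma \ref{nonlin}, the residuals \eqref{res} satisfy
\begin{equation}\label{step}
R_1-h=O_{s+1},\qquad R_2=O_s\ \text{ in }L^1_t
\end{equation}
with $s=\gamma+c$, and they have the localization required in Proposition \ref{lin}.

Given \eqref{step}, apply that proposition with $F_1=h-R_1$ and $F_2=-R_2$, and add the resulting corrections to $\psi,\vt,U,h$. Here we always linearize about the original solution and the original shear. The new residuals consist of terms of two types. The first are the remainders in Lemma \ref{nonlin}. The second are the $Q$-terms and shear terms that pair the new correction with the accumulated corrections, which are smaller than the leading terms by $M^{-c+o(1)}$. Both types gain $M^{-c}$ and retain the localization. So \eqref{step} holds with $s+c$ in place of $s$.

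We obtain approximations $\mathcal Y_i=(\psi,\vt,U,h)_i$ satisfying \eqref{step} with $s=\gamma+(i+1)c$. Sum them as in Borel's lemma:
\[
\mathcal Y=\mathcal Y_0+\sum_{i\ge1}\zeta\Big(\frac{t-t_{n_i}}{\tau_{n_i}}\Big)\zeta\Big(\frac{y-y_{n_i}}{\rho_{n_i}}\Big)(\mathcal Y_i-\mathcal Y_{i-1}).
\]
Here $\zeta$ is a smooth step function and $n_i$ increases rapidly. In each zone the sum is finite. In the zones with $n_i+3\le n<n_{i+1}+3$, it equals $\mathcal Y_i$ plus a cutoff of the next correction. If $n_i$ is large enough, the space-time $C^N$ norms of $R_1-h$ and $R_2$ in these zones are therefore at most $M^{-ic+3N+C}$ for all $N\le i$, with $C$ independent of $i$. Each layer is smooth up to time $T$. Hence $R_1-h$ and $R_2$ extend smoothly to $t=T$, with all derivatives vanishing where the zones accumulate.

By increasing the $n_i$, we also make the series for the slow functions $U$ and $h$ converge in every $C^N$, and obtain \eqref{close}. In the zones of index $n$, the fields $\nabla^\perp\psi$ and $\vt$ are at most $M^{-\gamma+o(1)}$ and their gradients are at most $M^{1-\gamma+o(1)}$. As $\lambda<\gamma$, their $C^\lambda$ norms are summable.

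Finally, extend the fields smoothly to $t<t_{n_0}$ so that they vanish for $t\le T/2$, keeping $\psi$ supported near the first layer. Define $f$ and $g$ by \eqref{force}.
\end{proof}

\section{Blowup and Anomalous Dissipation}\label{mixing}

Put $\Sigma=\{2\eta\le y\le2\pi-4\eta\}$ and $\delta=c/20$. To treat all diffusivities at once, we consider the velocities
\[
u^w(t,\cdot)=u(t,\cdot+w(t)),
\]
where $w$ is a continuous path. A \emph{curve of generation $n$} is a $C^1$ graph $y=\Gamma(x)$ with $|\Gamma'|\le2/\beta_{n+1}$, over an interval of length between $2\pi/M$ and $4\pi/M$. It carries the probability measure that is uniform in $x$. All our curves descend from points of $\Sigma$. They stay in the interior of $\Sigma'$ during the cascade, because the vertical displacements sum to $\sum_{n\geq n_0} M_n^{-\gamma+o(1)}\ll\eta$.

\begin{lemma}\label{curves}
Suppose $\sup|w|\le M^{-1-\delta}$, and let $\Psi$ be the backward flow of $u^w$ from a time in slot 10 of cycle $n$ to $t_n$. Up to an error $Cn^{-2}$ in total variation, $\Psi$ sends the measure on a curve of generation $n$ to a convex combination of measures on curves of generation $n-1$. The latter have slope $-(1+O(n^{-2}))/\beta$.

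The same holds for horizontal segments of length $M^{-1-3\delta}$, except for a set of centers in $\Sigma$ of measure at most $Cn^{-2}$.
\end{lemma}

\begin{proof}
In slots 6--8 use the coordinates $(\tilde X,y)$, where $\tilde X=M(x-\int U(t,y)\,dt)$. In these coordinates $u^w$ has $C^1$ norm at most $M^{-\gamma+o(1)}$. The path $w$ shifts the arguments by at most $M^{-\delta+o(1)}$. By \eqref{close}, the backward flow over these slots is therefore
\[
(\tilde X,y)\mapsto\Big(\tilde X+O(M^{-\gamma+o(1)}),\ \ y-\re(D(y)e^{i\tilde X})+O(M^{-\gamma-\delta+o(1)})\Big),
\]
with both errors measured in $C^1$. Lemma \ref{beam} and \eqref{ind} give $|D|=M^{-\gamma+o(1)}$ throughout $\Sigma'$, and \eqref{Kder} gives $|D'/D|\le M^{o(1)}$.

Along the given curve, $y$ varies by at most $M^{-1/2}$, so we may freeze $D$ and the background phase. In the remaining slots the flow is a linear horizontal shear. Its strength is $O(b/M)$ after the second window and $\beta+O(b/M)$ before it. Thus the image $(\tilde x(x),\tilde y(x))$ of the curve satisfies
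\begin{equation}\label{jac}
\tilde y'=S\big(\cos(Mx+\varphi_0)+O(M^{-\delta/2})\big),\qquad\tilde x'=-\beta S\big(\cos(Mx+\varphi_0)+O(M^{-\delta/2})\big),
\end{equation}
for constants $\varphi_0$ and $S=M^{1-\gamma+o(1)}$. Here we used $\beta S=M^{(1-\gamma)/2+o(1)}$ and $|\Gamma'|/S\le M^{-(1-\gamma)/2+o(1)}$.

Divide the curve into $n^4$ pieces of equal width. Discard those on which $|\cos(Mx+\varphi_0)|<n^{-2}$ somewhere. Their total mass is $O(n^{-2})$. On each remaining piece, $\tilde x'$ is constant up to a factor $1+O(n^{-2})$, and the image is a graph with the stated slope. Its width is at least $\beta S/(n^6M)$, which is much larger than $1/M_{n-1}$. We cut it into curves of generation $n-1$.

A horizontal segment is treated as a single piece, provided $|\cos(Mx+\varphi_0)|\ge2n^{-2}$ at its center. Its image is wide enough because $3\delta<(1-\gamma)/2$. For each $y$, the excluded centers have measure $O(n^{-2})$.
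\end{proof}

The constants in this lemma do not depend on $n_0$. Indeed, the bounds for the leading solution are uniform, and the corrections in Proposition \ref{exact} may be started as late as we wish.

\begin{proof}[Proof of Theorems \ref{main} and \ref{second}]
We may assume $\|\phi_0\|_{C^1}\le1$. Fix the solution of Proposition \ref{exact}.

\emph{The initial stirring.} We fill the interval $[0,T/2]$ with two smooth shears, keeping $\theta=0$. They are produced by a smooth force. We choose them so that the backward flow is
\[
(x,y)\mapsto(x',\ y-P_2\sin x'),\qquad x'=x-P_1\sin y .
\]
Consider the curves of generation $n_0-1$ given by Lemma \ref{curves}, pulled back to time $T/2$. They are graphs $x=x(y)$. Their Lipschitz constants are bounded above, and their heights are bounded below, by constants fixed by the cascade. Their measures are uniform in $y$ up to an error $Cn_0^{-2}$.

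As $P_1\to\infty$, the angle $x'$ becomes uniformly distributed and independent of $y$, uniformly over this family of graphs. The mean of the character with frequency $(l,l')\ne0$ over the image curve then has upper limit at most $|J_l(l'P_2)|$ in absolute value. This is zero if $l'=0$, and tends to zero as $P_2\to\infty$ otherwise. The unit ball of $C^1$ is uniformly approximated by trigonometric polynomials of a fixed degree. So we can choose $P_2$, and then $P_1$, such that every admissible $\phi_0$ has mean at most $C/n_0$ in absolute value on every image curve. By continuity, this persists for the flow of $u^w$ when $\sup|w|$ is small enough.

\emph{Horizontal averages.} Let $\mathsf A_n$ denote the average over centered horizontal segments of length $M_n^{-1-3\delta}$. Suppose that $n$ is large, that $\sqrt\kappa\le M_n^{-1-2\delta}$, and that $t$ is in slot 10 of cycle $n$. The stochastic representation of \eqref{tracer} is
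\[
\phi^\kappa(t,\cdot)=\mathbb E\,\phi_0\big(\Psi^w_{t,0}(\cdot)+w(0)\big),\qquad w(\sigma)=\sqrt{2\kappa}\,W_{t-\sigma},
\]
where $W$ is a planar Brownian motion and $\Psi^w$ is the backward flow of $u^w$. With probability $1-o(1)$ we have $\sup|w|\le M_n^{-1-\delta}$. On this event, Lemma \ref{curves} applies successively in the cycles $n,n-1,\dots,n_0$. Its errors sum to at most $C/n_0$. Using the initial stirring, and $|\phi^\kappa|\le1$ outside $\Sigma$, we obtain
\begin{equation}\label{avg}
\|\mathsf A_n\phi^\kappa(t)\|_{L^2}^2\le\|\mathsf A_n\phi^\kappa(t)\|_{L^1}\le C(\eta+n_0^{-1})+o(1)\le\varepsilon/4,
\end{equation}
provided $\eta$ and $n_0$ were chosen suitably at the outset.

\emph{Positive diffusivity.} For small $\kappa>0$, let $n$ be the largest index with $\sqrt\kappa\le M_n^{-1-2\delta}$. By \eqref{hier}, $\sqrt\kappa\ge M_n^{-1-2\delta-o(1)}$. By \eqref{balance}, some time $t$ in slot 10 satisfies $\|\nabla\phi^\kappa(t)\|_{L^2}\le C(\kappa\tau_n)^{-1/2}$. At that time
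\[
\|\phi^\kappa-\mathsf A_n\phi^\kappa\|_{L^2}\le M_n^{-1-3\delta}\|\nabla\phi^\kappa\|_{L^2}\le M_n^{-\delta+o(1)}.
\]
The $L^2$ norm is nonincreasing, so \eqref{avg} gives $\|\phi^\kappa(T)\|_{L^2}^2\le\varepsilon$ for all $\kappa$ below a threshold independent of $\phi_0$. Together with \eqref{balance}, this proves Theorem \ref{main}.

\emph{Zero diffusivity.} Before $T$ the flow is smooth and preserves area, so $\|\phi^0(t)\|_{L^2}$ is constant. Since $u$ is bounded, $\phi^0(t)$ has a weak limit $\phi^0(T)$. The functions $\mathsf A_n\phi^0(t_{n+1})$ have the same weak limit, and \eqref{avg} gives Theorem \ref{second}(ii).

\emph{Vorticity.} At the end of slot 7, in the frame of the window, \eqref{close} gives
\[
\nabla\times u=\re\big(iMVe^{iMx}\big)+O(M^{1-\gamma-c/2+o(1)})\qquad\text{on }\Sigma .
\]
By Lemma \ref{beam}, $|V|\ge M^{-\gamma-o(1)}$ there. Every open subset of $\Sigma$ contains a full horizontal wavelength once $n$ is large. This proves Theorem \ref{second}(i).
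\end{proof}

\section{Conclusions}\label{end}

Smooth forces acting on a Boussinesq fluid at rest can produce, in the presence of vertical viscosity, a singularity that occupies nearly the whole torus and dissipates passive scalars anomalously. The temperature cascade takes place in thin layers. Viscosity carries its horizontal oscillations to the rest of the fluid, and this is why the singular set can be so large.

Our results have three limitations. The proof uses forcing in both equations, so it says nothing about the unforced problem. It needs $\nu>0$, so it does not give anomalous dissipation for the inviscid system. Finally, the scalar that is dissipated is passive. We do not know whether the variance of the temperature itself can be dissipated anomalously under smooth forcing.

\begin{thebibliography}{99}

\bibitem{ACS} D. Adhikari, C. Cao, H. Shang, J. Wu, X. Xu and Z. Ye, Global regularity results for the 2D Boussinesq equations with partial dissipation, J. Differential Equations 260 (2016), 1893--1917.

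\bibitem{AB} L. Alp\"oge and T. Buckmaster, Blowup for the Boussinesq equations with smooth forcing, manuscript (2026).

\bibitem{AV} S. Armstrong and V. Vicol, Anomalous diffusion by fractal homogenization, Ann. PDE 11 (2025).

\bibitem{Blu} A. Blumenthal, Statistical properties for compositions of standard maps with increasing coefficient, Ergodic Theory Dynam. Systems 41 (2021).

\bibitem{BD} E. Bru\`e and C. De Lellis, Anomalous dissipation for the forced 3D Navier--Stokes equations, Comm. Math. Phys. 400 (2023), 1507--1533.

\bibitem{BSW} J. Burczak, L. Sz\'ekelyhidi Jr. and B. Wu, Anomalous dissipation and Euler flows, arXiv:2310.02934.

\bibitem{CW} C. Cao and J. Wu, Global regularity for the two-dimensional anisotropic Boussinesq equations with vertical dissipation, Arch. Ration. Mech. Anal. 208 (2013), 985--1004.

\bibitem{Chae} D. Chae, Global regularity for the 2D Boussinesq equations with partial viscosity terms, Adv. Math. 203 (2006), 497--513.

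\bibitem{CH} J. Chen and T. Y. Hou, Stable nearly self-similar blowup of the 2D Boussinesq and 3D Euler equations with smooth data I, II, arXiv:2210.07191, arXiv:2305.05660.

\bibitem{CHX} Chen, Hou and Xiang, On finite-time blow-up of the 2D inviscid Boussinesq equations, preprint (2026), as described in \cite{SWZ}.

\bibitem{CCS} M. Colombo, G. Crippa and M. Sorella, Anomalous dissipation and lack of selection in the Obukhov--Corrsin theory of scalar turbulence, Ann. PDE 9 (2023).

\bibitem{CM} D. C\'ordoba and L. Mart\'inez-Zoroa, Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source, arXiv:2410.22920.

\bibitem{DP} R. Danchin and M. Paicu, Global existence results for the anisotropic Boussinesq system in dimension two, Math. Models Methods Appl. Sci. 21 (2011), 421--457.

\bibitem{DEIJ} T. Drivas, T. Elgindi, G. Iyer and I.-J. Jeong, Anomalous dissipation in passive scalar transport, Arch. Ration. Mech. Anal. 243 (2022), 1151--1180.

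\bibitem{EL} T. Elgindi and K. Liss, Norm growth, non-uniqueness, and anomalous dissipation in passive scalars, Arch. Ration. Mech. Anal. 248 (2024).

\bibitem{HL} T. Y. Hou and C. Li, Global well-posedness of the viscous Boussinesq equations, Discrete Contin. Dyn. Syst. 12 (2005), 1--12.

\bibitem{OAI} OpenAI, Finite time blowup for the Euler equation, manuscript (2026); see also the exposition by F. Zheng, arXiv:2610.02509.

\bibitem{SW} A. Sarria and J. Wu, Blowup in stagnation-point form solutions of the inviscid 2d Boussinesq equations, J. Differential Equations 259 (2015), 3559--3576.

\bibitem{SWZ} F. Shao, D. Wei and Z. Zhang, Finite-time blow-up for axisymmetric Euler equations with swirl, arXiv:2612.10322.

\bibitem{Stu} G. Stupakov, Using the beam-echo effect for generation of short-wavelength radiation, Phys. Rev. Lett. 102 (2009), 074801.

\bibitem{Wat} G. N. Watson, A Treatise on the Theory of Bessel Functions, 2nd ed., Cambridge University Press, 1944.

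\bibitem{Zil} C. Zillinger, On echo chains in the linearized Boussinesq equations around traveling waves, SIAM J. Math. Anal. 55 (2023).

\end{thebibliography}

\end{document}
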